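\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}

\begin{document}
\title{Becker--D\"oring model: the Lifshitz--Slyozov law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Becker--D\"oring equations form a discrete drift-diffusion system on the half-line whose drift is governed by the boundary value of the solution. Above the critical mass the excess escapes to larger and larger clusters, and the theory of Lifshitz and Slyozov predicts that their volume grows linearly in time. We prove this law for the rates of diffusion-limited growth, for every supercritical mass and every finitely supported datum containing monomers. The upper and lower bounds hold at all large times and match up to constants. We also obtain the exact order of convergence to the critical equilibrium, and we show that the Lifshitz--Slyozov constant is the only possible limit of the rescaled supersaturation. The proofs rest on comparison principles for the boundary value and for the equation summed over sizes.
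\end{abstract}

\section{Introduction}

This paper deals with the large time behaviour of the Becker--D\"oring equations
\begin{equation}\label{BD}
\left\{
\begin{aligned}
c_l'&=J_{l-1}-J_l,\quad l\ge2,\\
c_1'&=-J_1-\textstyle\sum_{l\ge1}J_l,\\
J_l&=a_lc_1c_l-b_{l+1}c_{l+1},
\end{aligned}
\right.
\end{equation}
with the rates
\begin{equation}\label{rates}
a_l=l^\alpha,\qquad b_l=a_l\left(z_s+q\,l^{-\alpha}\right),\qquad 0<\alpha<1,\quad z_s,q>0.
\end{equation}
We choose units in which $z_s=1$, so that $b_l=a_l+q$. The mass
\[
\rho=\sum_{l\ge1}l\,c_l(t)
\]
does not depend on time.

Here $c_l$ is the concentration of clusters made of $l$ particles. A cluster evolves by capturing or releasing one monomer at a time. The system is a basic kinetic model of first order phase transitions. The exponent $\alpha=1/3$ describes diffusion-limited growth in three dimensions, the situation of Lifshitz and Slyozov \cite{LS}, and $\alpha=1/2$ describes interface-limited growth in two dimensions; see \cite{Pen,Nie}.

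The equilibria are the sequences $Q_lz^l$, $z\le1$, where $Q_1=1$ and $b_{l+1}Q_{l+1}=a_lQ_l$. Their mass is at most $\rho_s=\sum lQ_l<\infty$. The fate of a larger mass is described by the following classical result.

\begin{theorem}[\cite{BCP}, see also \cite{BC}]\label{th:BCP}
Let $c(0)\ge0$ be finitely supported, with mass $\rho>\rho_s$. Then \eqref{BD} has a unique global solution. It is positive for $t>0$, it conserves mass and its moments are locally bounded in time. Moreover $c_l(t)\to Q_l$ for every $l$ as $t\to\infty$.
\end{theorem}

The excess $\rho-\rho_s$ is thus carried to infinity, and the question is how fast. Formal expansions \cite{Pen,Vel} indicate that the large clusters obey the Lifshitz--Slyozov--Wagner (LSW) equation
\begin{equation}\label{LSW}
\partial_tg+\partial_x\big((u(t)x^\alpha-q)g\big)=0,\qquad \int_0^\infty xg\,dx=\rho-\rho_s,
\end{equation}
where $u=c_1-1$ is the supersaturation. This equation has a family of self-similar solutions, with sizes proportional to $t$ and $u=\kappa t^{-\alpha}$, where
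\[
\kappa\ge\kappa_*:=\min_{x>0}\frac{x+q}{x^\alpha}=\frac{q^{1-\alpha}}{\alpha^\alpha(1-\alpha)^{1-\alpha}}.
\]
The prediction of \cite{LS,Vel} is that solutions of \eqref{BD} follow this scaling, with $\kappa=\kappa_*$. For $\alpha=1/3$ it is the $t^{1/3}$ law for the radii.

Rates of convergence for \eqref{BD} are known below the critical mass \cite{JN,CL,MP,CEL1}. Above it, \eqref{LSW} has been derived from \eqref{BD} for sequences of rescaled solutions, on bounded intervals of rescaled time \cite{LM,Nie,Sch}. This does not determine the behaviour of one solution as $t\to\infty$. For \eqref{LSW} itself, that behaviour depends sensitively on the datum near the end of its support \cite{NP}. The method of Kohn and Otto \cite{KO} gives one-sided, time-averaged bounds for \eqref{LSW} \cite{DP} and for a diffusive version of it \cite{Con1}. The closest results to ours are those of Conlon \cite{Con2}, who proved pointwise bounds for \eqref{LSW} under conditions on the datum, and those of \cite{CDW,CD} on the diffusive Carr--Penrose model, whose drift is linear. To our knowledge the growth law has not been proved for any supercritical solution of \eqref{BD}--\eqref{rates}; see \cite{HY} for a survey. Our main result establishes it.

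\begin{theorem}[Lifshitz--Slyozov law]\label{th:main}
Let $c(0)\ge0$ be finitely supported, with $c_1(0)>0$ and $\rho>\rho_s$. There is a constant $C$ such that, for all large $t$,
\begin{equation}\label{main1}
\frac1{Ct^\alpha}\le c_1(t)-1\le\sum_{l\ge1}|c_l(t)-Q_l|\le\frac C{t^\alpha},
\end{equation}
and
\begin{equation}\label{main2}
\sum_{j\ge t/C}c_j(t)\ge\frac1{Ct},\qquad
\sum_{j\ge l}c_j(t)\le Ce^{-l^{1-\alpha}/C}+\frac Ct\,e^{-l/(Ct)}\quad\text{for all }l\ge1.
\end{equation}
In particular, for each $k>1$, the ratio $\sum l^kc_l(t)/t^{k-1}$ stays between two positive constants as $t\to\infty$.
\end{theorem}

The theorem covers the standard case of a datum made of monomers only. We can also identify the constant, in the following sense.

\begin{proposition}[Selection]\label{pr:sel}
For the solutions of Theorem \ref{th:main},
\[
\liminf_{t\to\infty}t^\alpha(c_1(t)-1)\le\kappa_*\le\limsup_{t\to\infty}t^\alpha(c_1(t)-1).
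\]
\end{proposition}

Thus none of the self-similar regimes with $\kappa>\kappa_*$ can describe the supersaturation, although they do occur for compactly supported solutions of \eqref{LSW}.

Our approach comes from the study of a cell polarisation model by Lepoutre, Meunier and Muller \cite{LMM}. In that model too the drift is set by the value of the solution at the origin. They compare the integrated density with sub- and supersolutions, which they call a concentration-comparison principle, and they deduce bounds on the boundary value. They also measure the solution against the equilibrium having the current boundary value. We use both ideas. For \eqref{BD}, pointwise comparison with a fixed equilibrium goes back to \cite{BCP}, tail sums are used in \cite{LM}, and a maximum principle for them gives uniform subcritical moments in \cite{CEL2}. The role of log-concavity in coarsening was brought out in \cite{Con2,CDW}. The main new step is Proposition \ref{pr:lin}, where the tail sums of a solution serve as a barrier for its own density.

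Two questions are left open. We do not prove that $t^\alpha(c_1-1)$, or the rescaled size distribution, has a limit. Nor do we treat rates in which the two exponents in \eqref{rates} differ.

The paper proceeds as follows. After some preliminaries, we show that $c_1-1$ is eventually positive and decays at some algebraic rate. Next we compare the large clusters with a solution of a linear problem which is log-concave beyond its maximum. We then prove the growth law for this linear problem. In the last section we return to \eqref{BD}.

\section{Notation and some basic facts}

From now on $c$ is a solution as in Theorem \ref{th:main}, and
\[
z=c_1,\qquad u=z-1,\qquad m=\frac1{1-\alpha}.
\]
By Theorem \ref{th:BCP}, $u(t)\to0$. We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ when $X\lesssim Y\lesssim X$. Constants may depend on $\alpha$, $q$ and $c(0)$. With $a_0=0$, let
\[
(\cL p)_l=za_{l-1}p_{l-1}-(za_l+b_l)p_l+b_{l+1}p_{l+1}.
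\]
Then $c_l'=(\cL c)_l$ for $l\ge2$. Regarding $z(t)$ as given, we also consider the linear problem
\begin{equation}\label{lin}
p_l'=(\cL p)_l,\qquad l\ge1.
\end{equation}
It is the forward equation of a non-explosive birth and death chain absorbed at $0$. Its solutions are the limits, as $R\to\infty$, of those of the system truncated by $p_{R+1}=0$.

We can write $\cL=\cA-k$, where
\begin{equation}\label{Ak}
\begin{aligned}
(\cA p)_l&=za_{l-1}(p_{l-1}-p_l)+b_{l+1}(p_{l+1}-p_l),\\
k_l&=u\,(a_l-a_{l-1})+e_l,\qquad e_l=2a_l-a_{l-1}-a_{l+1}.
\end{aligned}
\end{equation}
Since $a_l$ is a multiple of $\int_0^\infty(1-e^{-lx})x^{-1-\alpha}dx$, the sequences $a_l-a_{l-1}$ and $e_l$ are positive, decreasing and strictly convex for $l\ge1$. In particular $k$ is bounded, and the usual comparison principle holds: a subsolution which is below a supersolution initially and on the lateral boundary stays below it. We use it on finite ranges of sizes, and on half-lines for sequences that tend to $0$ as $l\to\infty$, locally uniformly in time. Functions may be only piecewise $C^1$ in time.

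Our barriers are built from $Q$, $1/a$ and $\chi_l=(Q_l/a_l)^{1/2}$. We have $\log Q_l\sim-qml^{1-\alpha}$. The sequence $\chi$ decreases from $\chi_1=1$, and $l^2Q_l\lesssim\chi_l$. For $l\ge2$,
\begin{equation}\label{LQ}
(\cL Q)_l=quQ_l,\qquad
\Big(\cL\frac1a\Big)_l=-q\Big(\frac1{a_l}-\frac1{a_{l+1}}\Big)\le-\frac{q\alpha}{2l\,a_l}.
\end{equation}
Since $2\chi_j/\chi_l\le Q_j/Q_l+a_l/a_j$, it follows that
\begin{equation}\label{Lchi}
(\cL\chi)_l\le\frac q2\Big(u-\frac\alpha{2l}\Big)\chi_l,\qquad l\ge2.
\end{equation}

Finally, the second moment $\mathcal M=\sum l^2c_l$ satisfies
\[
\mathcal M'=2\sum_l\big(ula_l+a_l-q(l-1)\big)c_l\le2|u|\rho^{1-\alpha}\mathcal M^\alpha+2\rho.
\]
Theorem \ref{th:BCP} gives $u\to0$ and $\mathcal M\to\infty$, so $\mathcal M=o(t^m)$. By Jensen's inequality there is therefore a function $\Lambda(t)\to\infty$ such that, for large $t$ and every $n$,
\begin{equation}\label{excess}
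\sum_{l>n}lc_l\ge\frac{\rho-\rho_s}2\quad\Longrightarrow\quad
\sum_{l>n}a_lc_l\ge\frac{\Lambda(t)}t\quad\text{and}\quad\sum_{l>n}c_l\ge t^{-m}.
\end{equation}

\begin{remark}
A cluster of size $l$ has drift $ua_l-q$. In particular a Dirac mass at the size $(q/u)^{1/\alpha}$ is a steady state of \eqref{LSW}. Coarsening stalls whenever the large clusters have nearly equal sizes, and the main difficulty is to rule this out at all scales.
\end{remark}

\section{Moving equilibria and first estimates on $c_1(t)$}

The aim of this section is to prove that $0<u(t)\lesssim t^{-\beta}$ for large $t$ and some $\beta>0$. We first bound the small clusters. We then examine the equation for $c_1$ at a time when $c_1$ touches a barrier.

\subsection{Bounds on the small clusters}

\begin{lemma}\label{lem:dens}
Let $K\ge1$ and $0<\eta\le1$. If $u\le\eta$ on $[T,t]$, then for all $l$
\[
c_l(t)\le\rho\chi_l+C_K\big((t-T)^{\alpha-1}+\eta^K\big).
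\]
\end{lemma}

\begin{proof}
By \eqref{Lchi}, $(\cL\chi)_l$ can be positive only if $l>\alpha/(2\eta)$. Hence $(\cL\chi)_l\le C_K\eta^Kl^{-2}$. By \eqref{LQ}, if $\mu_0$ is a large enough multiple of $\eta^K$, then $\cL(\rho\chi+\mu_0/a)\le0$ for $l\ge2$. Let
\[
\mu'=-\frac{q\alpha}4\,\mu\,(\mu/\rho)^m,\qquad\mu(T)=\rho,
\]
so that $\mu(t)\lesssim(t-T)^{\alpha-1}$. The strict inequality $c_l<\rho\chi_l+(\mu_0+\mu)/a_l$ holds at time $T$. As $c_l\le\rho/l$, it also holds at all times for $l=1$ and for large $l$. At a first contact we would have $\mu/a_l\le\rho/l$, that is $1/l\ge(\mu/\rho)^m$, and
\[
\frac{\mu'}{a_l}\le(\cL c)_l\le-\frac{q\alpha\mu}{2l\,a_l}.
\]
This contradicts the equation for $\mu$.
\end{proof}

In the next two lemmas $n$ is a large integer, $I=[t-n^2,t]$, and we assume that
\begin{equation}\label{window}
-\frac12\le u\le\frac\alpha{4n}\quad\text{on }I.
\end{equation}
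We call $w\ge0$ a \emph{majorant} of $d$ if, on $I$, we have $w_l'\ge(\cL w)_l$ for $2\le l\le n$ and $w_{n+1}\ge d_{n+1}$. If $d_{n+1}\le\mu$ for a constant $\mu\ge0$, then \eqref{LQ} provides the majorant
\begin{equation}\label{maj}
w_l=\mu\,\frac{a_{n+1}}{a_l},\qquad\text{for which}\quad\sum_{l\le n}a_lw_l\le2n^2\mu.
\end{equation}

\begin{lemma}\label{lem:box}
Let $\theta\ge0$. Assume that on $I$ we have $d_1\le\theta$ and, for $2\le l\le n$, $d_l\lesssim1$ and $d_l'\le(\cL d)_l+\theta\chi_l/l$. If $w$ is a majorant of $d$, then
\[
d_l(t)\le C(\theta+\chi_n)\chi_l+w_l(t),\qquad l\le n.
\]
\end{lemma}

\begin{proof}
By \eqref{Lchi} and \eqref{window}, $(\cL\chi)_l\le-q\alpha\chi_l/(8l)$ for $2\le l\le n$. Hence $d$ stays below the supersolution
\[
w_l(s)+C\Big(\theta+\chi_n^{-1}e^{-q\alpha(s-t+n^2)/(8n)}\Big)\chi_l,\qquad s\in I.
\]
It remains to note that $e^{-q\alpha n/8}\lesssim\chi_n^2$.
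\end{proof}

\subsection{The boundary value at a contact point}

We introduce the uptake of monomers by the large clusters, and the distance to the equilibrium having the current boundary value:
\[
S_n=\sum_{l>n}(ua_l-q)c_l,\qquad\Delta_n=\sum_{l\le n}|c_l-Q_lz^l|.
\]

\begin{lemma}\label{lem:trace}
Assume \eqref{window} and let $0\le\theta\le n^{-3}$.
\begin{enumerate}
\item[(i)] If $u(s)\le u(t)+\theta(t-s)$ on $I$ and $w$ is a majorant of $c$, then at time $t$
\[
S_n+\frac q2\Delta_n\le C\Big(\theta+\chi_n+\sum_{l\le n}(1+u_-a_l)w_l\Big).
\]
\item[(ii)] If $u(s)\ge u(t)-\theta(t-s)$ on $I$, then at time $t$
\[
-S_n+\frac q2\Delta_n\le C(\theta+\chi_n).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Upper signs refer to (i) and lower signs to (ii). Set $Z(s)=z(t)\pm\theta(t-s)$ and $E_l(s)=Q_lZ(s)^l$. On $I$ we have $1/4\le Z\le1+2/n$. Thus, for $l\le n+1$,
\[
E_l\lesssim Q_l,\qquad|E_l'|\lesssim\theta\chi_l/l,\qquad b_l-Za_l\ge q/2.
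\]
Moreover
\[
(\cL E)_l=(z-Z)\Big(\frac{b_l}Z-a_l\Big)E_l,\qquad l\ge2.
\]
Since $\pm(z-Z)\le0$, the sequence $d=\pm(c-E)$ satisfies the assumptions of Lemma \ref{lem:box}, with $C\theta$ in place of $\theta$. In case (i) we use the given majorant. In case (ii) we use \eqref{maj} with $\mu=CQ_n$.

The equation for $c_1$ reads $z'=-2z^2+b_2c_2+\sum_{l\ge2}(b_l-za_l)c_l$. At time $t$ we have $E_1=z$ and $b_lE_l=za_{l-1}E_{l-1}$. Therefore
\[
z'(t)=\sum_{l=2}^n\omega_l(c_l-E_l)-za_nE_n-S_n,\qquad\omega_l=q-ua_l+b_2\mathbf 1_{l=2},
\]
where $q/2\le\omega_l\lesssim1+u_-a_l$. The contact assumption gives $\pm z'(t)\ge-\theta$. Writing $d_l=2(d_l)_+-|d_l|$, we obtain
\[
\pm S_n+\sum_{l=2}^n\omega_l|d_l|\le\theta+za_nE_n+2\sum_{l=2}^n\omega_l(d_l)_+.
\]
Lemma \ref{lem:box} bounds the right-hand side as claimed.
\end{proof}

\subsection{Decay and sign of the supersaturation}

We fix $K=2m(7+1/\alpha)$ and $\beta=(1-\alpha)/K$. Note that $\beta<1/14$.

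\begin{proposition}\label{pr:decay}
We have $u(t)\le Ct^{-\beta}$ for large $t$.
\end{proposition}

\begin{proof}
Let $\eta=\eta(T)=\max\{T^{-\beta},\sup_{s\ge T}u(s)\}$, which tends to $0$. We show that $u\le\eta/2$ on $[4T,\infty)$ when $T$ is large. This gives $\eta(4T)\le4^{-\beta}\eta(T)$, and the result follows by iteration.

Put $n=\lceil\eta^{-1/2}\rceil$ and $R=\lceil(8q/\eta)^{1/\alpha}\rceil\ge n$. For $t\ge2T$ and $l\ge n$, Lemma \ref{lem:dens} yields $c_l\lesssim\eta^K$. We use this bound for $l\le\eta^{-K/2}$ and the mass for larger $l$, and get
\begin{equation}\label{tiny}
R\sum_{l\ge n}a_lc_l\le CR\,\eta^{K(1-\alpha)/2}\le\eta^6,\qquad t\ge2T.
\end{equation}
The truncated mass $P=\sum_l\min(l,R)c_l$ satisfies
\begin{equation}\label{dP}
P'=-za_Rc_R-S_R,
\end{equation}
so $|P'|\lesssim\eta^6$. With $\rho_n(z)=\sum_{l\le n}lQ_lz^l$, we claim that
\begin{equation}\label{slave}
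|P(t)-\rho_n(z(t))|\le\eta^2,\qquad t\ge3T.
\end{equation}
Let $s$ maximise $u(s)+\eta^3s$ over $[T,t]$. Then $z(s)\ge z(t)$ and $t-s\le\eta^{-3}$, whence $s-n^2\ge2T$. We apply Lemma \ref{lem:trace}(i) at time $s$, with $\theta=\eta^3$ and the majorant \eqref{maj} with $\mu=C\eta^K$. In view of \eqref{tiny} it gives $\Delta_n(s)\lesssim\eta^3$. Hence
\[
P(t)\ge P(s)-C\eta^3\ge\rho_n(z(s))-Cn\eta^3\ge\rho_n(z(t))-\eta^2.
\]
The opposite bound follows in the same way from Lemma \ref{lem:trace}(ii) and \eqref{tiny}, at a minimum point of $u(s)-\eta^3s$.

The function $\rho_n$ has derivative at least $1$, and at most $C$ on $[1,1+\eta]$. Let $P_0=\rho_n(1+\eta/3)$. By \eqref{slave}, for $t\ge3T$ we have $P\le P_0+C\eta$ and $P\le\rho_s+C\eta$. In particular \eqref{excess} applies with $R$ in place of $n$. Whenever $P\ge P_0$, \eqref{slave} gives $u\ge\eta/4$, and then \eqref{dP} gives
\[
P'\le-\frac\eta8\sum_{l>R}a_lc_l\le-\frac{\eta\,\Lambda(t)}{8t}.
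\]
As $\Lambda\to\infty$, we conclude that $P\le P_0$ on $[4T,\infty)$ if $T$ is large. There $u\le\eta/3+\eta^2\le\eta/2$.
\end{proof}

In the rest of the paper we take
\[
n=n(t)=\lceil t^{\beta/2}\rceil.
\]
For large $t$, condition \eqref{window} holds, any $\theta\lesssim1/t$ is allowed in Lemma \ref{lem:trace}, and $\chi_n$ is smaller than any power of $1/t$. Lemma \ref{lem:dens} on $[t/2,t]$ gives $c_l\le\rho\chi_l+Ct^{\alpha-1}$. Since $n^2t^{\alpha-1}\to0$, dominated convergence shows that $\sum_{l\le n}lc_l\to\rho_s$. Thus all three inequalities in \eqref{excess} hold with $n=n(t)$, for large $t$.

\begin{proposition}\label{pr:pos}
We have $u(t)>0$ for large $t$.
\end{proposition}

\begin{proof}
Suppose that $t$ is large, that $u(t)\le0$, and that the assumption of Lemma \ref{lem:trace}(ii) holds. By \eqref{excess},
\begin{equation}\label{neg}
|u(t)|\frac{\Lambda(t)}t+\frac q2\,t^{-m}\le C\theta.
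\end{equation}
If $t^mu(t)$ were unbounded below, it would reach a negative running minimum at arbitrarily large times. At such a time we may take $\theta=2m|u(t)|/t$, which contradicts \eqref{neg}. Hence there is $C_1$ such that $u\ge-C_1\tau^{-m}$ on $[\tau/4,\tau]$, for all large $\tau$.

Suppose now that $u(\tau)\le0$. Let $\theta=4C_1\tau^{-m-1}$ and let $t$ minimise $u(t)-\theta t$ over $[\tau/4,\tau]$. Then $t\ge3\tau/4$ and $u(t)\le0$. So \eqref{neg} holds, which is impossible for large $\tau$.
\end{proof}

We fix $t_0\ge1$ such that, for $t\ge t_0$, we have $0<u\le\alpha/(4n)$ and the three inequalities in \eqref{excess} hold with $n=n(t)$.

\section{Concentration-comparison principle and reduction to a linear problem}

In this section we replace the large clusters by a solution of \eqref{lin} whose shape is known. We begin by describing this shape.

\subsection{Log-concavity beyond the maximum}

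\begin{definition}
Let $0<r_*\le1$. A positive sequence $p$ belongs to $\cC(r_*)$ if the ratios $r_l=p_{l+1}/p_l$ satisfy
\begin{equation}\label{class}
r_{l-1}\ge\min(r_*,r_l),\qquad l\ge2.
\end{equation}
\end{definition}

In other words, once the ratios have dropped below $r_*$ they are nonincreasing.

\begin{lemma}\label{lem:class}
Assume that $z\ge r_*$ on $[t_1,t_2]$. Let $p$ solve \eqref{lin}, where $p(t_1)$ is a Dirac mass or a summable element of $\cC(r_*)$. Then $p(t)\in\cC(r_*)$ for $t_1<t\le t_2$.
\end{lemma}

\begin{proof}
For $0<r\le r_*$ let
\[
\varphi_l(r)=za_{l-1}/r-za_l-b_l+b_{l+1}r.
\]
If a sequence $h$ is positive, decreasing and strictly convex, then $r\le\min(z,1)$ gives
\[
z(h_{l-1}/r-h_l)+rh_{l+1}-h_l\ge(h_{l-1}-h_l)-r(h_l-h_{l+1})>0.
\]
Taking $h_l=a_l-a_{l-1}$ and then $h_l=e_l$, we find that $l\mapsto\varphi_l(r)$ is strictly increasing and strictly concave for $l\ge1$.

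By approximation it suffices to treat the system truncated by $p_{R+1}=0$, with a positive datum for which \eqref{class} is strict for $2\le l\le R-1$. Indeed we may multiply the initial ratios by $1+\varepsilon/l$, or replace the Dirac mass at $j$ by $e^{-(l-j)^2/\varepsilon}$. With $r_R=0$ we have
\[
g_l:=\frac{p_l'}{p_l}=\frac{za_{l-1}}{r_{l-1}}-za_l-b_l+b_{l+1}r_l,\qquad(\log r_l)'=g_{l+1}-g_l,
\]
the first term of $g_1$ being $0$.

Let $t$ be the first time at which equality occurs in \eqref{class}, let $l$ be the largest index with equality, and put $r=r_{l-1}(t)\le r_*$. Then $r_l\ge r$, and $r_{l-2}\ge r$ if $l\ge3$. Hence
\[
g_{l-1}\le\varphi_{l-1}(r)<\varphi_l(r)\le g_l.
\]
So $r_{l-1}'(t)>0$, and $r_{l-1}<r_*$ just before $t$.

We claim that also $r_{l-1}<r_l$ just before $t$. This is clear if $r_l(t)>r$. If $r_l(t)=r$, the choice of $l$ forces $r_{l+1}(t)<r$. Then
\[
\Big(\log\frac{r_l}{r_{l-1}}\Big)'=g_{l+1}-2g_l+g_{l-1}\le\varphi_{l+1}(r)-2\varphi_l(r)+\varphi_{l-1}(r)<0,
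\]
which proves the claim. Thus \eqref{class} fails before $t$, a contradiction.
\end{proof}

\subsection{Comparison of the tails}

We write $G_l[p]=\sum_{j\ge l}p_j$. Summing \eqref{lin} over sizes, we see that $G=G[p]$ solves
\begin{equation}\label{tail}
G_l'=za_{l-1}(G_{l-1}-G_l)+b_l(G_{l+1}-G_l),\qquad l\ge1.
\end{equation}
This equation has a comparison principle. It allows us to absorb all the clusters nucleated after $t_0$ into a bounded factor.

\begin{proposition}\label{pr:red}
There is a solution $p$ of \eqref{lin} on $[t_0,\infty)$, with finite moments, such that
\[
p(t)\in\cC(1),\qquad p_l\lesssim c_l,\qquad\sum_llp_l\asymp1.
\]
There is also $w\ge0$ with $w'\ge\cL w$ such that
\begin{equation}\label{dom}
c_l\le\rho\chi_l\mathbf 1_{l\le n(t)}+w_l,\qquad G_l[w]\lesssim G_l[p].
\end{equation}
All these bounds are uniform in $l\ge1$ and $t\ge t_0$.
\end{proposition}

\begin{proof}
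Let $l_0$ be the largest point of the support of $c(0)$. Let $\hat p$ solve \eqref{lin} on $[0,t_0]$, starting from the Dirac mass at $l_0$. On this interval $c_{l_0}$ and $\hat p_{l_0}$ are continuous and positive. Comparison on $\{l>l_0\}$, together with positivity for the remaining sizes, gives $\hat p_l(t_0)\asymp c_l(t_0)$ for all $l$.

For every $\gamma>t_0$, the function $\exp(\gamma't-(\gamma-t)l)$ is a supersolution on $[0,t_0]$ if $\gamma'$ is large, because $a_l=o(l)$. So $\hat p(t_0)$ decays faster than any exponential. By Lemma \ref{lem:class} it belongs to $\cC(r_*)$ with $r_*=\min(1,\min_{[0,t_0]}z)>0$. Its ratios are therefore less than $1$ and nonincreasing from some index $l_1$ on. We define $p$ by the datum
\[
p_l(t_0)=\hat p_{\max(l,l_1)}(t_0),
\]
which lies in $\cC(1)$ and is comparable with $c(t_0)$. Since $z\ge1$ after $t_0$, Lemma \ref{lem:class} gives $p(t)\in\cC(1)$. Since $p_1\le G_1[p](t_0)\lesssim z$, comparison on $\{l\ge2\}$ gives $p\lesssim c$. In particular $\sum lp_l\lesssim1$.

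Choose $C_0$ with $c(t_0)\le C_0p(t_0)$, and let $w$ solve
\[
w_l'=(\cL w)_l+\sigma(t)\mathbf 1_{l=n(t)+1}\quad(l\ge1),\qquad\sigma=\rho za_n\chi_n,\qquad w(t_0)=C_0p(t_0).
\]
By \eqref{Lchi}, $\rho\chi_l\mathbf 1_{l\le n}+w_l$ is a supersolution for $l\ge2$ between the jumps of $n$. It increases at these jumps, and it is at least $\rho\ge z$ at $l=1$. This proves the first bound in \eqref{dom}.

The tails of $w$ solve \eqref{tail} with the source $\sigma\mathbf 1_{l\le n+1}$. Define $\Gamma$ by
\[
\Gamma'=\sigma/G_{n+1}[p],\qquad\Gamma(t_0)=C_0.
\]
Then $\Gamma G[p]$ is a supersolution of the same equation, so $G[w]\le\Gamma G[p]$. Consequently, by \eqref{excess},
\[
\Gamma G_{n+1}[p]\ge G_{n+1}[c]\ge t^{-m},\qquad\text{whence}\quad\Gamma'/\Gamma\le t^m\sigma(t).
\]
The last function is integrable, so $\Gamma$ is bounded and \eqref{dom} holds. Finally
\[
\frac{\rho-\rho_s}2\le\sum_{l>n}lc_l\le\sum_lG_l[w]\lesssim\sum_lG_l[p]=\sum_llp_l.\qedhere
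\]
\end{proof}

\section{Bounded mass and linear growth}

Let $p$ be given by Proposition \ref{pr:red}. We set
\[
G=G[p],\qquad N=G_1,\qquad M=\sum_llp_l,\qquad L=\frac MN,\qquad f=\max_lp_l.
\]
The number $N$ decreases, since $N'=-b_1p_1$. This section uses only three facts: $u\ge0$, $p\in\cC(1)$ and $M\asymp1$. We show that they prevent $p$ from concentrating near one size.

\begin{proposition}\label{pr:lin}
For $t\ge t_0$ we have $f\asymp N^2$ and $N\asymp1/t$.
\end{proposition}

The proof is divided into several lemmas.

\subsection{The position and the height of the maximum}

Let $l_*=l_*(t)$ be the first index with $r_{l_*}<1$. Then $p$ is nondecreasing up to $l_*$ and decreasing afterwards, so that $f=p_{l_*}$.

\begin{lemma}\label{lem:shape}
The following properties hold.
\begin{enumerate}
\item[(i)] $L-N/f\le l_*\le2L$ and $f\ge N/(4L)$.
\item[(ii)] If $G_l\le N/2$, then $l\ge L/2$.
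\item[(iii)] $G_l\le4N\,2^{-l/(3L)}$ for all $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ratio $G_l/p_l$ is nonincreasing. This is clear for $l\le l_*$. For $l\ge l_*$ it follows from $G_l/p_l=1+r_l+r_lr_{l+1}+\cdots$. Hence $G_l\le Np_l/f$ for $l\ge l_*$, and $M=\sum G_l\le l_*N+N^2/f$. Since $p$ is nondecreasing up to $l_*$, its mean $L$ is at least $l_*/2$. By Markov's inequality the sizes $l\le2L$ carry at least $N/2$, so $2Lf\ge N/2$. This proves (i).

The monotonicity of $G_l/p_l$ means that $G$ is log-concave. Thus $G_{1+ij}/N\le(G_{1+j}/N)^i$ for all integers $i,j\ge0$. Taking $j=l-1$ gives $M\le2(l-1)N$ in case (ii). Taking $j=\lceil2L\rceil$ gives (iii).
\end{proof}

Recall that $L\asymp1/N$, and define
\[
\lambda(t)=uN^{1-\alpha}+N^{2-\alpha}>0.
\]
Since $u\ge0$, the sequence $k$ of \eqref{Ak} is positive, decreasing and convex. Moreover $k_l\asymp ul^{\alpha-1}+l^{\alpha-2}$ and $k_l-k_{l+1}\lesssim k_l/l$. Therefore
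\begin{equation}\label{kk}
k_{l_*}\gtrsim\lambda,\qquad k_l-k_{l+1}\le C_1\lambda N\quad\text{for }l\ge L/4.
\end{equation}
At the maximum we have $p_{l_*}'\le-k_{l_*}f$. The function $f$ is locally the maximum of finitely many $C^1$ functions, so it is locally Lipschitz and
\begin{equation}\label{df}
\lambda\lesssim-f'/f\quad\text{almost everywhere.}
\end{equation}

\subsection{The tail as a barrier for the density}

We measure the defect of $p$ to the left of its maximum by
\[
y_l=1-\frac1f\max_{j\le l}p_j.
\]
Thus $y_l=1-p_l/f$ for $l\le l_*$, and $y_l=0$ for $l\ge l_*$. On a bounded time interval only finitely many $y_l$ can be nonzero. Since $b$ is increasing, \eqref{tail} shows that
\begin{equation}\label{super}
G'\ge\cA G.
\end{equation}

\begin{lemma}\label{lem:touch}
Let $\psi$ be $C^1$ in time and positive on a range of sizes that contains $[1,l_*]$ at all the times considered. Suppose that $y<\psi$ on this range before time $t$, and that $y_l(t)=\psi_l(t)$. Then $l<l_*$ and, at time $t$,
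\[
\psi_l'-(\cA\psi)_l\le(k_l-k_{l+1})\frac{G_l}f.
\]
\end{lemma}

\begin{proof}
Put $j=l_*(t)$. As $y_l(t)>0$, we have $l<j$ and $p_l<p_j$. For $s<t$ close to $t$, the size $l$ is thus still to the left of the maximum, and
\[
\psi_l(s)>y_l(s)\ge1-p_l(s)/p_j(s).
\]
The two ends are equal at $s=t$. Hence, at time $t$,
\[
\psi_l'\le-\Big(\frac{p_l}{p_j}\Big)'\le(\cA y)_l+(k_l-k_j)\frac{p_l}f.
\]
At the contact $(\cA y)_l\le(\cA\psi)_l$. By convexity $k_l-k_j\le(j-l)(k_l-k_{l+1})$, and by monotonicity $(j-l)p_l\le G_l$.
\end{proof}

\begin{lemma}\label{lem:flat}
There is a constant $C_2\ge1$ such that $y_l\le C_2G_l/N$ for all $l$ and all $t\ge t_0$.
\end{lemma}

\begin{proof}
Take $\psi=B(t)G$, with
\[
B(t)=\frac1{f(t_0)}+\frac2{N(t)}+2C_1\int_{t_0}^t\frac{\lambda N}f\,ds.
\]
Initially $y<\psi$, because $G_l\ge f$ for $l\le l_*$. At a first contact $G_l\le1/B\le N/2$, so $l\ge L/2$ by Lemma \ref{lem:shape}(ii). Then Lemma \ref{lem:touch}, \eqref{super} and \eqref{kk} give $B'\le C_1\lambda N/f$, which is false. Hence $y<BG$ at all times.

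It remains to bound $B$. We use \eqref{df}, integrate by parts, and recall that $1/f\lesssim N^{-2}$ by Lemma \ref{lem:shape}(i):
\[
\int_{t_0}^t\frac{\lambda N}f\,ds\lesssim\int_{t_0}^tN\Big(\frac1f\Big)'ds\le\frac{N(t)}{f(t)}+\int_{t_0}^t\frac{|N'|}f\,ds\lesssim\frac1{N(t)}.\qedhere
\]
\end{proof}

The next lemma shows that, if the peak were very high, this bound could be propagated without increasing the factor $1/N$. The peak would then extend down to $l=1$.

\begin{lemma}\label{lem:peak}
The ratio $f/N^2$ is bounded on $[t_0,\infty)$.
\end{lemma}

\begin{proof}
Suppose not. For large $\Omega$, let $t_2$ be the first time at which $f/N^2=\Omega$, and put $\nu=N(t_2)$. In this proof the constants do not depend on $\Omega$.

Since $f$ decreases, $\nu^2\le f(t_0)/\Omega$. So there is $t_1\in(t_0,t_2)$ with $N(t_1)=4C_2\nu$. On $[t_1,t_2]$ we have
\[
N\asymp\nu,\qquad\Omega\nu^2\le f\le(4C_2)^2\Omega\nu^2.
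\]
By \eqref{df} and Lemma \ref{lem:shape}(i), it follows for large $\Omega$ that
\begin{equation}\label{stage}
\int_{t_1}^{t_2}\lambda\,ds\lesssim1,\qquad\frac1\nu\lesssim\frac L2\le l_*\le\frac{C_3}\nu\quad\text{on }[t_1,t_2].
\end{equation}
Let $\varepsilon=\Omega^{-1/2}$. For $l\le C_3/\nu$ consider the positive barrier
\[
\psi_l(t)=\frac{G_l(t)}{4\nu}+\varepsilon\Big(C_3+1-\nu l+C_4\int_{t_1}^t\lambda\,ds\Big),
\]
where $C_4$ will be chosen below. Lemma \ref{lem:flat} gives $y<\psi$ at time $t_1$.

Assume that a first contact occurs in $(t_1,t_2]$, at a size $l$. For $l\le j\le l_*$,
\[
1-\frac{p_j}f\le\psi_j\le\psi_l-\varepsilon\nu(j-l)\le1-\varepsilon\nu(j-l).
\]
Summing over $j$ gives $N\ge\varepsilon\nu f(l_*-l)^2/2$, that is $l_*-l\lesssim\Omega^{-1/4}/\nu$. For large $\Omega$ we therefore have $l\ge l_*/2\ge L/4$. Lemma \ref{lem:touch} and \eqref{kk} yield
\[
\psi_l'-(\cA\psi)_l\le C_1\lambda N^2/f\le C\varepsilon\lambda.
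\]
On the other hand, by \eqref{super},
\[
\psi_l'-(\cA\psi)_l\ge\varepsilon\big(C_4\lambda+\nu(b_{l+1}-za_{l-1})\big)\ge\varepsilon(C_4\lambda-\nu ua_l)\ge\varepsilon(C_4-C)\lambda.
\]
The constants $C$ do not depend on $C_4$. We fix $C_4$ so large that these two bounds are incompatible.

There is thus no contact. By \eqref{stage}, at time $t_2$ we have $y_l\le1/4+C\varepsilon\le1/2$ for all $l\le l_*$. Consequently $\nu\ge fl_*/2\gtrsim\Omega\nu$, which is absurd for large $\Omega$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{pr:lin}]
Lemmas \ref{lem:shape}(i) and \ref{lem:peak} give $f\asymp N^2$. Hence $-N'=b_1p_1\lesssim N^2$, and $N\gtrsim1/t$.

Conversely, let $s<t$ with $N(t)\ge N(s)/2$. Then $f(s)\lesssim f(t)$, so $\int_s^t\lambda\lesssim1$ by \eqref{df}. By H\"older's inequality,
\[
M'=u\sum_la_lp_l-qN\le C\lambda-qN.
\]
As $M$ is bounded, $\int_s^tN\lesssim1$, that is $t-s\lesssim1/N(s)$. So $N$ goes from $2^{-j}N(t_0)$ to $2^{-j-1}N(t_0)$ in a time at most $C2^j$. Summing over $j$ gives $N\lesssim1/t$.
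\end{proof}

\section{Supercritical mass and the Lifshitz--Slyozov law}

We now transfer these bounds to $c$, and we recover $c_1$ by a second use of Lemma \ref{lem:trace}.

\subsection{Proof of Theorem \ref{th:main}}

By Proposition \ref{pr:lin}, $G_l\ge N-lf\gtrsim1/t$ as long as $l/t$ is less than a small constant. Since $p\lesssim c$, this gives the first bound in \eqref{main2}. The second one follows from \eqref{dom} and Lemma \ref{lem:shape}(iii). The statement on moments is a consequence of \eqref{main2}. With \eqref{dom} and H\"older's inequality we also obtain, for large $t$,
\begin{equation}\label{NA}
\sum_{l>n}c_l\asymp\frac1t,\qquad\sum_{l>n}a_lc_l\asymp t^{\alpha-1},\qquad\sum_lw_l\lesssim\frac1t.
\end{equation}
Since $n$ is nondecreasing, the function $w$ of \eqref{dom} is a majorant of $c$ on $[t-n(t)^2,t]$.

Suppose that $t^\alpha u(t)$ reaches its running maximum over $[t_0,t]$ at a large time $t$. Then Lemma \ref{lem:trace}(i) applies with $\theta=2u(t)/t$, and gives $S_n\le C/t$. By \eqref{NA}, $u(t)t^{\alpha-1}\lesssim1/t$. Hence $t^\alpha u$ is bounded.

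Suppose next that $t^\alpha u(t)$ reaches its running minimum at a large time $t$. As $u>0$, Lemma \ref{lem:trace}(ii) applies with $\theta=0$, and gives $S_n\ge-C\chi_n$. By \eqref{NA}, $u(t)t^{\alpha-1}\gtrsim1/t$. Hence $t^\alpha u$ is bounded away from zero.

Finally, by \eqref{LQ}, the sequences $d=\pm(c-Q)$ satisfy $d_1=\pm u$ and $d'=\cL d\pm quQ$ for $l\ge2$. We apply Lemma \ref{lem:box} with $\theta=Ct^{-\alpha}$. The majorant is $w$ for the upper sign, and \eqref{maj} with $\mu=Q_n$ for the lower sign. This gives $\sum_{l\le n}|c_l-Q_l|\lesssim t^{-\alpha}$. By \eqref{NA} the sizes $l>n$ contribute $O(1/t)$, and \eqref{main1} follows. \qed

\subsection{Proof of Proposition \ref{pr:sel}}

Assume first that $t^\alpha u\ge\kappa>\kappa_*$ for all large $t$. There is an interval $[x_1,x_2]$, with $0<x_1<x_2$, on which $\kappa x^\alpha-q\ge x$. Let $\phi$ be smooth and nondecreasing, equal to $0$ on $[0,x_1]$ and to $1$ on $[x_2,\infty)$. Let $\tilde p$ solve \eqref{lin} from a large time $T$, starting from a unit Dirac mass at some $j\ge x_2T$. Since $\sum\tilde p_l\le1$, Taylor's formula gives
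\[
\frac d{dt}\sum_l\phi\Big(\frac lt\Big)\tilde p_l\ge\frac1t\sum_l\phi'\Big(\frac lt\Big)\Big(ua_l-q-\frac lt\Big)\tilde p_l-Ct^{\alpha-2}\ge-Ct^{\alpha-2}.
\]
If $T$ is large, then $\sum\tilde p_l\ge1/2$ for all $t\ge T$. But $p\ge p_j(T)\tilde p$ with $p_j(T)>0$. This contradicts $N\to0$.

Assume now that $t^\alpha u\le\kappa<\kappa_*$ for all large $t$. By the definition of $\kappa_*$, we have $ua_l-q\le(\kappa/\kappa_*)\,l/t$ for every $l$. Proposition \ref{pr:lin} and Lemma \ref{lem:shape}(iii) show that $M_s=\sum l^sp_l\asymp t^{s-1}$ for each fixed $s\ge0$. For an integer $j\ge2$ we then have
\[
M_j'\le j\sum_ll^{j-1}(ua_l-q)p_l+C_jM_{j-2+\alpha}\le\Big(\frac{j\kappa}{\kappa_*}+o(1)\Big)\frac{M_j}t.
\]
Hence $j-1\le j\kappa/\kappa_*$, which is false for large $j$. \qed

\end{document}
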